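\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
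\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\FFlat}{\mathrm{FFlat}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator*{\colim}{colim}

\title{Finite flat powers and Suslin's Hurewicz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Suslin's conjecture that, for every infinite field $F$ and every $n$, the image of the Hurewicz homomorphism $K_n(F)\to K_n^M(F)$ is $(n-1)!\,K_n^M(F)$. The same holds for regular local rings containing an infinite field and for all local $\Q$-algebras. The proof uses a version of the motivic extended powers, formed as motivic colimits over the stack of finite flat schemes, to show that the Hurewicz homomorphism is governed by a stable cohomology operation.
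\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper settles a conjecture of Suslin on the relation between Quillen and Milnor $K$-theory. Our starting point is the construction of extended powers as motivic colimits, due to Bachmann, Elmanto and Heller \cite{BEH}.

To state the conjecture, let $R$ be a local ring with infinite residue field. The homology stability theorems of Suslin \cite{Sus} and Nesterenko--Suslin \cite{NS} give a homomorphism
\[
h_n: K_n(R)\to H_n(\GL(R))\cong H_n(\GL_n(R))\to H_n(\GL_n(R))/H_n(\GL_{n-1}(R))\cong K_n^M(R),
\]
in which the first arrow is the Hurewicz map. On products of units, $h_n$ is multiplication by $\pm(n-1)!$. Its image therefore contains $(n-1)!\,K_n^M(R)$. In 1984 Suslin conjectured that equality holds for every infinite field \cite{Sus}.

The following examples give the topological model for the conjecture and the cases that were known.

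\begin{example}
By a theorem of Bott, the $n$-th Chern class of a complex vector bundle on $S^{2n}$ is divisible by $(n-1)!$. The map $h_n$ is also an $n$-th Chern class (see Lemma~\ref{lem:hurewicz-chern}).
\end{example}

\begin{example}
For $n\le 2$ there is nothing to prove. Suslin showed that the case $n=3$ is equivalent to the degree three part of Milnor's conjecture on quadratic forms. That was later proved by Merkurjev--Suslin and by Rost.
\end{example}

\begin{example}
Asok, Fasel and Williams translated the conjecture into a statement about $\A^1$-homotopy sheaves of $\GL_n$ and proved it for $n=5$ \cite{AFW}. R\"ondigs then proved it for $n=4$ \cite{Ron}. Both results assume that the characteristic is not $2$ or $3$, and both use computations of homotopy sheaves of motivic spheres.
\end{example}

To our knowledge the conjecture was open for every $n\ge 6$. We prove it in all degrees and all characteristics.

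\begin{theorem}[Theorem~\ref{thm:main}]
Let $n\ge1$ and let $R$ be a local ring containing an infinite field. Suppose that $R$ is regular (for example, a field), or that $(n-1)!$ is invertible in $R$. Then
\[
h_n(K_n(R))=(n-1)!\,K_n^M(R).
\]
\end{theorem}

\subsection{Why motivic powers?}
The Chern class $c_n$ is an unstable operation, so it has no formal reason to commute with transfers. After completing at a prime, however, every element of $K_n(F)$ comes from the $j$-th step of the motivic filtration for some $j>n/2$. This step is represented by the space
\[
\cK_j=\Omega^\infty\Sigma^{2j,j}\kgl,
\]
where $\kgl$ is the effective $K$-theory spectrum. We show that all motivic cohomology classes of weight less than $2j$ on $\cK_j$ are stable.

The reason is the weight shift emphasized in \cite{BEH}. The $r$-th motivic extended power of $T^j$ is a motivic colimit of Thom spaces of rank $rj$, indexed by finite \'etale schemes of degree $r$. We form the analogous colimit over finite flat schemes of degree $d$. The resulting \emph{finite flat powers} are the layers of a filtration of $\Sigma^\infty\cK_j$. A finite scheme with $r$ geometric points contributes in weight $rj$. Below weight $2j$ only the schemes with one point are visible, and their contribution is linear in $T^j$.

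This stable range can also be derived from the $\mathbb P^1$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH}. Our direct proof is modeled on Voevodsky's use of symmetric powers in \cite{Voe-zero}.

\subsection{Stable operations on fields}
Once $c_n$ is stable, the conjecture becomes a question about the effect of maps $\kgl\to\Sigma^{2m,m}\HZ$ on fields. The \emph{degree} of such a map is its value on the $m$-th power of the Bott element.

\begin{theorem}[Theorem~\ref{thm:stable}]
Let $\varphi:\kgl\to\Sigma^{2m,m}\HZ$ be a map in $\SH(\Q)$ of degree $d\neq0$, with $m\ge1$. Let $N$ be the largest power of a prime $\ell$ dividing $2d$. Then for every field $F$ of characteristic zero and every $n$, the map
\[
2\varphi:\pi_{2m-n,m-n}(\kgl/N)(F)\to K_n^M(F)/N
\]
is zero.
\end{theorem}

If $\ell$ is odd, or if $-1$ is a square in $F$, the source is generated by transfers of products of symbols with classes defined over number fields. This use of the norm residue theorem is due to Kahn \cite{Kahn93,Kahn02}, and in these cases the theorem follows quickly.

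The remaining case, which includes all formally real fields, is the main difficulty. Divisibility does not descend from $F(\sqrt{-1})$ to $F$: the number $16$ is an eighth power in $\Q(\sqrt{-1})$ but not in $\Q$. We show that over $F(\sqrt{-1})$ the quotient ``$\varphi/d$'' has a canonical value modulo $2$. Its Galois invariance lets us descend, at the cost of the factor $2$ in the theorem. That cost can be paid, because for $n\ge5$ the stable operation attached to $c_n$ is divisible by $2$ (Proposition~\ref{prop:even}). The cases $n=3,4$ reduce to $\mathrm{Sq}^2(\tau)=0$. The results of \cite{AFW,Ron} are not used in the proof.

\subsection{Organization}
In \S\ref{sec:powers} we define the finite flat powers and deduce the stable range for the spaces $\cK_j$ (Corollary~\ref{cor:range}).

In \S\ref{sec:chern} we turn Chern classes into stable operations and compute these modulo $2$.

In \S\ref{sec:fields} we study the effect of stable operations on fields.

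In \S\ref{sec:suslin} we prove Suslin's conjecture. As an application we determine the sheaves $\mathbf S_n$ which occur in the first unstable $\A^1$-homotopy sheaves of the spaces $\BGL_n$ (Corollary~\ref{cor:sheaves}).

Appendix~\ref{app} states the main results that we take from the literature.

\subsection{Notation and conventions}
Motivic spectra are defined over $\Q$ unless we say otherwise. We write $\one$ for the sphere spectrum, $T=\A^1/(\A^1\setminus0)$, and $T^j$ for its smash powers. A motivic spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the objects $\Sigma^{2q,q}\Sigma^\infty_+X$ with $X$ smooth. The motivic cohomology of such a spectrum vanishes in weights less than $q$. Coefficients are integral unless indicated.

For a motivic spectrum $E$ and a field $F$ over the base, $\pi_{a,b}E(F)$ is the group of homotopy classes of maps $\Sigma^{a,b}\one\to E$ over $F$. We write $E/N$ for the smash product of $E$ with the topological Moore spectrum $\mathbb S/N$. The maps $\beta$ and $\iota$ are those of the cofiber sequence
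\begin{equation}\label{eq:bott}
\Sigma^{2,1}\kgl\xrightarrow{\beta}\kgl\xrightarrow{\iota}\HZ .
\end{equation}

\section{Finite flat powers: definition and first properties}\label{sec:powers}

In this section we extend the motivic extended powers of $T^j$ from finite \'etale schemes to finite flat schemes. Recall from \cite[\S2.1]{BEH} that a morphism of presheaves $\alpha:\mathcal X\to\SH(-)$ on smooth $\Q$-schemes has a motivic colimit, given by
\begin{equation}\label{eq:colim}
M(\alpha)\simeq\colim_{(U,\,x\in\mathcal X(U))}(U\to\Spec\Q)_\sharp\,\alpha(x)\in\SH(\Q).
\end{equation}

\subsection{Construction}
Let $\FFlat_d$ be the presheaf sending $U$ to the groupoid of finite locally free $U$-schemes of degree $d$.

\begin{construction}
Let $d,j\ge1$ and let $Z\to U$ be finite locally free of degree $d$. Denote by $V_j(Z)\to U$ the vector bundle whose sections are the morphisms $f:Z\to\A^j$. Let
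\[
V_j^\circ(Z)\subset V_j(Z)
\]
be the locus where $f$ is nonzero at some point of the fiber of $Z$. It is the image of an open subset of $V_j(Z)\times_UZ$ under a finite locally free map. Hence it is open, and its formation commutes with base change. We put
\[
P_j(Z)=\Sigma^\infty\bigl(V_j(Z)/V_j^\circ(Z)\bigr)\in\SH(U).
\]
This defines a morphism of presheaves $P_j:\FFlat_d\to\SH(-)$.

Adjoining to $f$ a coordinate pulled back from $U$ gives a map $\A^1\times V_j(Z)\to V_{j+1}(Z)$. It carries $(\A^1\setminus0)\times V_j(Z)$ and $\A^1\times V_j^\circ(Z)$ into $V_{j+1}^\circ(Z)$. We obtain a natural map $T\wedge P_j(Z)\to P_{j+1}(Z)$.
\end{construction}

\begin{definition}
The \emph{$d$-th finite flat power} of $T^j$ is the motivic colimit
\[
D_d^\fl(T^j)=M\bigl(P_j:\FFlat_d\to\SH(-)\bigr).
\]
We call the induced map $T\wedge D_d^\fl(T^j)\to D_d^\fl(T^{j+1})$ the \emph{assembly map}.
\end{definition}

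\begin{example}
If $p:Z\to U$ is \'etale, then $V_j^\circ(Z)$ is the complement of the zero section and $P_j(Z)$ is the norm $p_\otimes(T^j)$ \cite[Lemma 4.4]{BH}. The motivic colimit of $P_j$ over the substack of \'etale schemes is thus the extended power $D_d^\mot(T^j)$ of \cite[\S5]{BEH}.
\end{example}

\subsection{The weight shift}

\begin{proposition}\label{prop:weights}
Let $d,j\ge1$.
\begin{enumerate}
\item The spectrum $D_d^\fl(T^j)$ is $j$-effective.
\item The cofiber of the assembly map $T\wedge D_d^\fl(T^j)\to D_d^\fl(T^{j+1})$ is $(2j+1)$-effective.
\end{enumerate}
\end{proposition}

\begin{proof}
Colimits and the functors $(U\to\Spec\Q)_\sharp$ preserve $q$-effective objects. By \eqref{eq:colim}, it suffices to prove both statements for $P_j(Z)\in\SH(U)$. Effectivity can be tested at the points of $U$ \cite[Proposition B.3]{BH}. So we may replace $U$ by the spectrum of a field $\kappa$ of characteristic zero.

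The scheme $Z_{\mathrm{red}}$ is then \'etale over $\kappa$, say of degree $r\ge1$. Restriction of functions is a linear surjection $V_j(Z)\to V_j(Z_{\mathrm{red}})$, and $V_j^\circ(Z)$ is the preimage of the complement of $0$. Therefore
\[
P_j(Z)\simeq P_j(Z_{\mathrm{red}})\simeq\Sigma^\infty T^{rj},
\]
and the first equivalence respects the assembly maps. This proves (1). If $r=1$, the assembly map is an equivalence. If $r\ge2$, its source $\Sigma^\infty T^{rj+1}$ and its target $\Sigma^\infty T^{r(j+1)}$ are both $(2j+1)$-effective. This proves (2).
\end{proof}

\subsection{The spaces of effective \texorpdfstring{$K$}{K}-theory}
Put $\cK_j=\Omega^\infty\Sigma^{2j,j}\kgl$.

\begin{proposition}\label{prop:filtration}
For $j\ge1$, the spectrum $\Sigma^\infty\cK_j$ has an exhaustive increasing filtration, starting from $0$, with layers $D_d^\fl(T^j)$ for $d\ge1$. The bonding map $T\wedge\cK_j\to\cK_{j+1}$ respects the filtrations and induces the assembly maps on the layers.
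\end{proposition}

\begin{proof}
We use the model $\cK_j\simeq L_\mot\cZ_j$ of Theorem~\ref{thm:model}, where $\cZ_j=h(\A^j)\sslash h(\A^j\setminus0)$. It is enough to evaluate presheaves on connected smooth schemes $U$.

A pair $(Z,f)\in h(\A^j)(U)$ is canonically the sum of two parts: the union of the connected components of $Z$ which meet $f^{-1}(0)$, and the union of the others. So $\cZ_j(U)$ is the groupoid of pairs in which every connected component meets $f^{-1}(0)$. Restriction maps are given by pulling back and then discarding the components that miss $f^{-1}(0)$. The pairs of degree at most $d$ form a subpresheaf $\cZ_j^{\le d}$. These subpresheaves exhaust $\cZ_j$, and $\cZ_j^{\le0}=*$.

Let $\cV\subset h(\A^j)$ consist of the pairs of degree $d\ge1$. Let $\cV'\subset\cV$ consist of those having a connected component that misses $f^{-1}(0)$. The map $\cV\to\cZ_j^{\le d}$ induces an equivalence
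\[
\cV/\cV'\simeq\cZ_j^{\le d}/\cZ_j^{\le d-1},
\]
as one sees on sections over $U$.

Let $\cV^\circ\subset\cV$ consist of the pairs such that $f$ is nonzero at some point of each fiber. A connected component of $Z$ surjects onto $U$, so $\cV'\subset\cV^\circ$. Over a henselian local base, $Z$ is a finite disjoint union of local schemes. If $f$ is nonzero at the closed point of one of them, then that component misses $f^{-1}(0)$. Hence $\cV'\to\cV^\circ$ is a Nisnevich equivalence.

The pullback of the pair $(\cV,\cV^\circ)$ along a map $Z:U\to\FFlat_d$ is $(V_j(Z),V_j^\circ(Z))$. Colimits of presheaves are universal, so \eqref{eq:colim} gives $\Sigma^\infty(\cV/\cV^\circ)\simeq D_d^\fl(T^j)$. Finally, the bonding map adjoins to $f$ a coordinate pulled back from $U$. It respects all of these subpresheaves, and on the layers it is the assembly map.
\end{proof}

\begin{corollary}\label{cor:range}
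Let $j\ge1$ and let $\Lambda$ be $\Z$ or $\Z/N$. The map
\[
H^{a-2j,n-j}(\kgl;\Lambda)\to\widetilde H^{a,n}(\cK_j;\Lambda)
\]
is an isomorphism for $n<2j$ and all $a$. Both groups vanish for $n<j$.
\end{corollary}

\begin{proof}
We have $\kgl\simeq\colim_s\Sigma^{-2s,-s}\Sigma^\infty\cK_s$. By Propositions~\ref{prop:weights} and~\ref{prop:filtration}, the map from the $s$-th term to the next has $s$-effective cofiber. Thus the cofiber of $\Sigma^\infty\cK_j\to\Sigma^{2j,j}\kgl$ is $2j$-effective, which gives the first claim. The second holds because $\kgl$ is effective.
\end{proof}

\section{Chern classes as stable operations}\label{sec:chern}

We now apply the stable range to the Chern classes $c_n\in H^{2n,n}(\BGL)$.

\subsection{The operations \texorpdfstring{$\varphi_{j,m}$}{phi}}
By \eqref{eq:bott}, the space $\cK_1$ is the fiber of the rank map $\Z\times\BGL\to\Z$, so $\cK_1\simeq\BGL$. Multiplication by $\beta^{j-1}$ gives a map $\cK_j\to\BGL$. We keep the notation $c_n$ for the pullback of the Chern class. By Corollary~\ref{cor:range}, $c_n$ vanishes on $\cK_j$ for $0<n<j$.

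\begin{definition}
For $0\le m<j$, let
\[
\varphi_{j,m}\in H^{2m,m}(\kgl)
\]
be the class corresponding to $c_{j+m}$ on $\cK_j$ under Corollary~\ref{cor:range}. The \emph{degree} of a class $\varphi\in H^{2m,m}(\kgl)$ is the integer $\varphi(\beta^m)\in H^{0,0}(\Spec\Q)=\Z$.
\end{definition}

\begin{lemma}\label{lem:relations}
Let $0\le m<j$.
\begin{enumerate}
\item $\varphi_{j+1,m}=\pm(j+m)\,\varphi_{j,m}$.
\item The degree of $\varphi_{j,m}$ is $\pm(j+m-1)!$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $n=j+m$. The composite $T\wedge\cK_j\to\cK_{j+1}\to\BGL$ factors through the map $T\wedge\BGL\to\BGL$ given by multiplication with the Bott class. Up to sign, this class is $[\mathcal O(1)]-1$ on $\mathbb P^1\simeq T$. Put $t=c_1(\mathcal O(1))$, so that $t^2=0$. If $E$ is a vector bundle with Chern roots $x_1,\dots,x_r$, the total Chern class of $([\mathcal O(1)]-1)([E]-r)$ is
\[
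(1+t)^{-r}\prod_i\frac{1+x_i+t}{1+x_i}=1+t\sum_{q\ge1}(-1)^q\sum_ix_i^q .
\]
By Newton's identity, $\sum_ix_i^n$ is $\pm n\,c_n$ plus a sum of products of Chern classes of positive index. Since $n<2j$, each such product has a factor of index less than $j$, and so vanishes on $\cK_j$. Hence $c_{n+1}$ restricts to $\pm n\,t\,c_n$ on $T\wedge\cK_j$. The claim follows from the injectivity in Corollary~\ref{cor:range}.

(2) By construction $\varphi_{j,m}\circ\beta^m=\varphi_{j+m,0}$. The class $\varphi_{1,0}$ has degree $\pm1$, because $c_1$ of the Bott class is $\pm t$. Now apply (1) repeatedly.
\end{proof}

\subsection{Example: operations of weight one}

\begin{lemma}\label{lem:theta}
We have $\varphi_{1,0}=\pm\iota$. The group $H^{2,1}(\kgl)$ is infinite cyclic, generated by a class $\theta=\pm\varphi_{2,1}$ of degree $2$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:range}, $H^{0,0}(\kgl)\cong H^{2,1}(\BGL)=\Z\,c_1$. Comparing degrees gives the first claim. It follows that $\cK_2$ is the fiber of $c_1:\BGL\to\mathrm B\mathbb G_m$, that is, $\cK_2\simeq\BSL$. So $H^{2,1}(\kgl)\cong H^{6,3}(\BSL)=\Z\,c_3$. The degree of the generator is given by Lemma~\ref{lem:relations}.
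\end{proof}

\begin{corollary}\label{cor:theta}
Let $m\ge1$ and let $\varphi\in H^{2m,m}(\kgl)$ have degree $d$. Then $d$ is even and $\varphi\circ\beta^{m-1}=\frac d2\,\theta$.
\end{corollary}

\begin{proof}
The class $\varphi\circ\beta^{m-1}$ lies in $H^{2,1}(\kgl)$ and has degree $d$.
\end{proof}

\subsection{Reduction modulo two}

\begin{proposition}\label{prop:even}
We have $\theta\equiv\mathrm{Sq}^2\iota\pmod 2$. For $2\le m<j$, the class $\varphi_{j,m}$ is divisible by $2$ in $H^{2m,m}(\kgl)$.
\end{proposition}

\begin{proof}
Let $\psi_m$ be the reduction of $\varphi_{m+1,m}$ modulo $2$. For $m\ge1$, the splitting principle and the Cartan formula give the Wu formula
\[
\mathrm{Sq}^2c_{2m}=c_1c_{2m}+c_{2m+1}\in H^{*,*}(\BGL;\Z/2).
\]
Pull it back to $\cK_{m+1}$, where $c_1=0$. By Corollary~\ref{cor:range} we get $\psi_m=\mathrm{Sq}^2\varphi_{m+1,m-1}$. By Lemma~\ref{lem:relations}, $\varphi_{m+1,m-1}=\pm(2m-1)\varphi_{m,m-1}$. Thus
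\[
\psi_m=\mathrm{Sq}^2\psi_{m-1}.
\]
The case $m=1$ is the first claim. Since $\psi_0$ is the reduction of an integral class, the Adem relation $\mathrm{Sq}^2\mathrm{Sq}^2=\tau\,\mathrm{Sq}^3\mathrm{Sq}^1$ gives $\psi_2=0$. Hence $\psi_m=0$ for all $m\ge2$. Finally, $\varphi_{j,m}$ is an integer multiple of $\varphi_{m+1,m}$, again by Lemma~\ref{lem:relations}.
\end{proof}

\begin{remark}
The classes $\varphi_{j,m}$ are motivic relatives of the integral multiples of the Chern character constructed by Adams \cite{Adams}.
\end{remark}

\section{Stable operations on the \texorpdfstring{$K$}{K}-theory of fields}\label{sec:fields}

In this section all fields have characteristic zero. We fix a prime $\ell$, and $N,N'$ denote powers of $\ell$. We put
\[
k_0=\Q\ \text{ if $\ell$ is odd},\qquad k_0=\Q(\sqrt{-1})\ \text{ if $\ell=2$}.
\]
Every finite extension of $k_0$ has $\ell$-cohomological dimension $2$.

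\subsection{Linear operations}
For a field $F$ put
\[
A^m_n(F;\Z/N)=\pi_{2m-n,m-n}(\kgl/N)(F).
\]
This is the $n$-th homotopy group, with coefficients in $\Z/N$, of the $(n-m)$-th step of the motivic filtration of $K(F)$. From \eqref{eq:bott} we get exact sequences
\begin{equation}\label{eq:rows}
A^{m-1}_n(F;\Z/N)\xrightarrow{\beta}A^m_n(F;\Z/N)\xrightarrow{\iota}H^{n-2m}(F,\Z/N(n-m)).
\end{equation}
By connectivity, $A^m_n=0$ for $m<0$, and $\iota$ identifies $A^0_n(F;\Z/N)$ with $K_n^M(F)/N$.

A unit $u\in F^\times$ defines an element $[u]\in\pi_{-1,-1}\one(F)$, which acts as a map $A^m_n\to A^m_{n+1}$. There are also transfers along finite field extensions. Both structures are natural in the motivic spectrum. On motivic cohomology they are the usual product with $\{u\}$ and the usual transfer.

\begin{definition}
A \emph{linear operation} $\psi:A^m(\Z/N)\to K^M/N'$ is a family of homomorphisms
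\[
A^m_n(F;\Z/N)\to K_n^M(F)/N',
\]
for $n\in\Z$ and fields $F$ over $k_0$. We require it to commute with extension of scalars, with transfers, and with multiplication by units.
\end{definition}

\begin{example}
A class $\varphi\in H^{2m,m}(\kgl)$, smashed with $\mathbb S/N$, gives a linear operation $A^m(\Z/N)\to K^M/N$. We denote it by $\varphi$ as well. It is defined and natural on all fields of characteristic zero.
\end{example}

\subsection{Generators}
The next lemma, and the generators that it produces, are due to Kahn \cite{Kahn93,Kahn02}. We include the proof.

\begin{lemma}\label{lem:cores}
Let $F$ be a field over $k_0$ and let $a,i\ge0$. Let $L/F$ be the smallest extension over which $\mu_N^{\otimes a}$ is constant. Then the transfer
\[
H^i_\et(L,\mu_N^{\otimes(i+a)})\to H^i_\et(F,\mu_N^{\otimes(i+a)})
\]
is surjective.
\end{lemma}

\begin{proof}
Write $N=\ell^r$. The group $G=\mathrm{Gal}(L/F)$ is a subgroup of $(\Z/N)^\times$. If $\ell=2$, its elements are represented by integers congruent to $1$ modulo $4$. So $G$ is cyclic. Transfers along extensions of degree prime to $\ell$ are surjective, so we may assume that $G$ has order $\ell^s>1$.

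Let a generator $g$ of $G$ act on $\mu_N^{\otimes a}$ by the integer $u$. Then $v_\ell(u-1)=r-s$, and hence $v_\ell(u^{\ell^s}-1)=r$. A generator $\omega$ of $\mu_N^{\otimes a}$ therefore gives an exact sequence of Galois modules
\[
0\to\Z_{(\ell)}[G]\xrightarrow{g-u}\Z_{(\ell)}[G]\xrightarrow{1\mapsto\omega}\mu_N^{\otimes a}\to0 .
\]
Tensoring with the \'etale motivic complex $\Z_{(\ell)}(i)$, we get an exact sequence
\[
H^i_\et(L,\Z_{(\ell)}(i))\to H^i_\et(F,\mu_N^{\otimes(i+a)})\to H^{i+1}_\et(L,\Z_{(\ell)}(i)).
\]
The first map is $\alpha\mapsto\tr_{L/F}(\alpha\,\omega)$. The last group is zero by Theorem~\ref{thm:BK}.
\end{proof}

\begin{proposition}\label{prop:determined}
Let $m\ge1$. A linear operation $\psi:A^m(\Z/N)\to K^M/N'$ with $\psi\circ\beta^{m-1}=0$ is zero.
\end{proposition}

\begin{proof}
We argue by induction on $m$, the case $m=1$ being trivial. Let $m\ge2$. By induction, $\psi\circ\beta=0$.

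Let $k/k_0$ be the smallest extension over which $\mu_N^{\otimes m}$ is constant, and let $\omega\in H^0(k,\Z/N(m))$ be a generator. The obstruction to lifting $\omega$ along $\iota$ lies in $\pi_{-3,-m-1}(\kgl/N)(k)$. By \eqref{eq:bott} and connectivity, this group has a finite filtration whose layers are subquotients of the groups $H^{3+2s}(k,\Z/N(m+1+s))$ with $s\ge0$. These vanish by Theorem~\ref{thm:BK}, since $\mathrm{cd}_\ell(k)=2$. So $\omega$ lifts to some $t\in A^m_{2m}(k;\Z/N)$. As $2m>2$, we also have
\[
\psi(t)\in K^M_{2m}(k)/N'=0 .
\]

Now let $F$ be a field over $k_0$, let $L$ be a compositum of $F$ and $k$, and let $x\in A^m_n(F;\Z/N)$. Put $i=n-2m$. If $i<0$ then $\iota(x)=0$. If $i\ge0$, Lemma~\ref{lem:cores} and Theorem~\ref{thm:BK} show that $\iota(x)$ is an integral combination of classes $\tr_{L/F}(\{u_1,\dots,u_i\}\,\omega)$. By \eqref{eq:rows}, $x$ is therefore an integral combination of elements
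\[
\tr_{L/F}\bigl([u_1]\cdots[u_i]\,t\bigr)
\]
and an element in the image of $\beta$. All of these are killed by $\psi$.
\end{proof}

\subsection{Fields containing a square root of \texorpdfstring{$-1$}{-1}}
In this subsection $\ell=2$. We construct a canonical retraction from $A^m$ to Milnor $K$-theory modulo $2$. It uses a $\tau$-self map of a Moore spectrum, of the kind studied in \cite{BEO}.

\begin{construction}\label{cons:lambda}
We work in $\SH(k_0)$. Let $\zeta\in k_0$ be a square root of $-1$. Since $\langle-1\rangle=1$ over $k_0$, we have $4[\zeta]=[\zeta^4]=0$ in $\pi_{-1,-1}\one(k_0)=K_1^{MW}(k_0)$ \cite[Lemma 3.14]{Morel}. Choose
\[
\tilde\tau\in\pi_{0,-1}(\one/4)(k_0)
\]
with boundary $[\zeta]$. Its image in $H^0(k_0,\Z/4(1))=\mu_4$ is a generator.

The identity of $\mathbb S/2$ has order $4$, so it extends to a map $\mu:\mathbb S/4\wedge\mathbb S/2\to\mathbb S/2$. Let $q:\mathbb S/4\to\mathbb S/2$ be the restriction of $\mu$ to the bottom cell of the second factor. Let $C$ be the cofiber of
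\[
v=\mu\circ(\tilde\tau\wedge\mathrm{id}):\Sigma^{0,-1}\one/2\to\one/2 .
\]
The restriction of $v$ to the bottom cell is $q\tilde\tau$, so $q\tilde\tau$ maps to zero in $C$.

An $\HZ$-linear map $\Sigma^{0,-1}\HZ/2\to\HZ/2$ is determined by its restriction to the bottom cell, because $H^{-1}(k_0,\Z/2(1))=0$. Hence $\HZ\wedge v$ is multiplication by $\tau$. By Theorem~\ref{thm:BK}, the group $\pi_{a,b}(\HZ\wedge C)(F)$ is $K^M_{-a}(F)/2$ if $a=b$, and is zero otherwise. Also $\pi_{a,b}(\kgl\wedge C)(F)=0$ for $a<b$. Thus \eqref{eq:bott} gives isomorphisms
\[
\pi_{2m-n,m-n}(\kgl\wedge C)(F)\xleftarrow{\ \beta^m\ }\pi_{-n,-n}(\kgl\wedge C)(F)\xrightarrow{\ \iota\ }K_n^M(F)/2
\]
for $m\ge0$. Composing them with the map induced by $\one/4\xrightarrow{q}\one/2\to C$, we get linear operations
\[
\lambda:A^m(\Z/4)\to K^M/2
\]
satisfying $\lambda\circ\beta=\lambda$, $\lambda(1)=1$ and $\lambda(\tilde\tau)=0$. For $N\ge4$ we define $\lambda$ on $A^m(\Z/N)$ by first applying a fixed reduction map $\mathbb S/N\to\mathbb S/4$.
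\end{construction}

If $N$ divides $2d$, multiplication by $d$ induces a map $K_n^M(F)/2\to K_n^M(F)/N$. We write it as $z\mapsto d\cdot z$.

\begin{proposition}\label{prop:lambda}
Let $m\ge1$.
\begin{enumerate}
\item Let $\varphi\in H^{2m,m}(\kgl)$ have degree $d$, and let $N\ge4$ divide $2d$. Then $\varphi=d\cdot\lambda$ as linear operations $A^m(\Z/N)\to K^M/N$.
\item The map $\lambda$ for a field $F$ does not depend on the embedding $k_0\to F$. In particular, it commutes with all automorphisms of $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We first prove that
\begin{equation}\label{eq:theta-lambda}
\theta=2\cdot\lambda:A^1(\Z/4)\to K^M/4 .
\end{equation}
By \eqref{eq:rows} and Theorem~\ref{thm:BK}, the groups $A^1_*(F;\Z/4)$ are generated by $\beta$ and $\tilde\tau$ under multiplication by units. Both sides of \eqref{eq:theta-lambda} send $\beta$ to $2$. The restriction of $\theta$ along $\one\to\kgl$ lies in $H^{2,1}(\Spec\Q)=0$. Since $\tilde\tau$ comes from $\one/4$, we get $\theta(\tilde\tau)=0=\lambda(\tilde\tau)$. This proves \eqref{eq:theta-lambda}.

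Now let $y\in A^1_n(F;\Z/N)$. By \eqref{eq:theta-lambda} we can write $\theta(y)=2z$, where $z\in K_n^M(F)/N$ lifts $\lambda(y)$. Corollary~\ref{cor:theta} gives
\[
\varphi(\beta^{m-1}y)=\tfrac d2\,\theta(y)=dz=d\cdot\lambda(\beta^{m-1}y).
\]
Apply Proposition~\ref{prop:determined} to $\varphi-d\cdot\lambda$.

(2) Let $\lambda'$ be the linear operation obtained by replacing each embedding $k_0\to F$ with its conjugate. The class $\theta$ is defined over $\Q$, so \eqref{eq:theta-lambda} shows that $2\cdot\lambda=2\cdot\lambda'$ on $A^1(\Z/4)$.

The map $2\cdot:K_n^M(F)/2\to K_n^M(F)/4$ is injective. Indeed, $\mu_4$ is constant over $F$, so this map is $H^n_\et(F,\Z/2)\to H^n_\et(F,\Z/4)$. Its kernel is the cokernel of $H^{n-1}_\et(F,\Z/4)\to H^{n-1}_\et(F,\Z/2)$, which vanishes by Theorem~\ref{thm:BK}.

Thus $\lambda=\lambda'$ on $A^1(\Z/4)$. By Proposition~\ref{prop:determined}, they agree on $A^m(\Z/4)$ as well.
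\end{proof}

\subsection{Descent to arbitrary fields}

\begin{theorem}\label{thm:stable}
Let $m\ge1$ and let $\varphi\in H^{2m,m}(\kgl)$ have degree $d\ne0$. Let $N$ be the largest power of $\ell$ dividing $2d$. Then
\[
2\varphi:A^m_n(F;\Z/N)\to K_n^M(F)/N
\]
is zero for every field $F$ of characteristic zero and every $n$.
\end{theorem}

\begin{proof}
If $\ell$ is odd, then $N$ divides $d/2$. The linear operation $\varphi\circ\beta^{m-1}$ is zero by Corollary~\ref{cor:theta}, and we conclude by Proposition~\ref{prop:determined}.

Let $\ell=2$. Since $d$ is even, $N\ge4$. Let $x\in A^m_n(F;\Z/N)$. If $-1$ is a square in $F$, then $2\varphi(x)=2d\cdot\lambda(x)=0$ by Proposition~\ref{prop:lambda}(1).

Otherwise, put $L=F(\sqrt{-1})$, let $\sigma$ generate $\mathrm{Gal}(L/F)$, and put $z=\lambda(x_L)\in K_n^M(L)/2$. Then
\[
2\varphi(x)=\tr_{L/F}\bigl(\varphi(x_L)\bigr)=d\cdot\tr_{L/F}(z).
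\]
By Proposition~\ref{prop:lambda}(2) we have $\sigma z=z$. So the restriction of $\tr_{L/F}(z)$ to $L$ is $z+\sigma z=0$. By Theorem~\ref{thm:BK}(3), $\tr_{L/F}(z)$ is the class of $\{-1\}w$ for some $w\in K^M_{n-1}(F)$. The element $\{-1\}w$ is killed by $2$ already in $K_n^M(F)$. As $d$ is even, $d\cdot\tr_{L/F}(z)=0$.
\end{proof}

\section{Suslin's conjecture}\label{sec:suslin}

We now combine the results of \S\ref{sec:chern} and \S\ref{sec:fields}, and remove the restriction on the characteristic by rigidity.

\subsection{Vanishing of \'etale Chern classes}
Fix $n\ge3$ and a prime $\ell$, and let $N$ be the largest power of $\ell$ dividing $(n-1)!$. For a $\Z[1/\ell]$-algebra $R$, the universal \'etale Chern class \cite{Soule} gives a natural pointed map
\begin{equation}\label{eq:chern-space}
\BGL(R)^+\to\Omega^\infty\bigl(R\Gamma_\et(R,\mu_N^{\otimes n})[2n]\bigr).
\end{equation}
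The homotopy groups of the target are killed by $N$, so the map extends uniquely to the $\ell$-completion of the source. On $\pi_n$ we obtain natural maps
\[
c_n^\et:K_n(R)\to K_n(R;\Z_\ell)\xrightarrow{\ \hat c_n\ }H^n_\et(R,\mu_N^{\otimes n}).
\]
For a field, \eqref{eq:chern-space} is the \'etale realization of the motivic Chern class.

\begin{proposition}\label{prop:adic}
Let $F$ be a field of characteristic different from $\ell$ whose $\ell$-adic cyclotomic character has infinite image. Then $\hat c_n$ vanishes on $K_n(F;\Z_\ell)$.
\end{proposition}

\begin{proof}
Suppose first that $F$ has characteristic zero. Put $j=\lfloor n/2\rfloor+1$ and $m=n-j$, so that $1\le m<j$. Let $x\in K_n(F;\Z_\ell)$.

The cofiber of $\beta^j:\Sigma^{2j,j}\kgl\to\kgl$ is built from the spectra $\Sigma^{2q,q}\HZ$ with $0\le q\le n/2$. After taking sections over $F$ and completing at $\ell$, their $n$-th homotopy groups are $H^{2q-n}(F,\Z_\ell(q))$. By Theorem~\ref{thm:BK}, this group is zero if $2q<n$. If $2q=n$, it is the group of Galois invariants of $\Z_\ell(q)$, which is zero by assumption. So $x$ lifts to a class $\tilde x$ in the $n$-th homotopy group of the completed sections of $\Sigma^{2j,j}\kgl$.

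Let $\bar x\in A^m_n(F;\Z/N)$ be the reduction of $\tilde x$. By the definition of $\varphi_{j,m}$,
\[
\hat c_n(x)=\varphi_{j,m}(\bar x)\in K_n^M(F)/N\cong H^n_\et(F,\mu_N^{\otimes n}).
\]
The class $\varphi_{j,m}$ has degree $\pm(n-1)!$ by Lemma~\ref{lem:relations}. There are three cases.
\begin{enumerate}
\item If $\ell$ is odd, apply Theorem~\ref{thm:stable} to $\varphi_{j,m}$.
\item If $\ell=2$ and $n\ge5$, then $m\ge2$. By Proposition~\ref{prop:even} we can write $\varphi_{j,m}=2\varphi$. The degree $d$ of $\varphi$ satisfies $2d=\pm(n-1)!$. Apply Theorem~\ref{thm:stable} to $\varphi$.
\item If $\ell=2$ and $n\in\{3,4\}$, then $N=2$ and $m=1$. The class $\varphi_{j,1}$ is an odd multiple of $\theta$. Proposition~\ref{prop:even} gives $\hat c_n(x)=\mathrm{Sq}^2(y)$, where $y\in H^{n-2}(F,\Z/2(n-1))$ is the image of $\tilde x$. By Theorem~\ref{thm:BK}, $y$ is a sum of classes $[u_1]\cdots[u_{n-2}]\,\tau$. The operation $\mathrm{Sq}^2$ is stable, so it commutes with the $[u_i]$, and $\mathrm{Sq}^2(\tau)=0$ by instability \cite[Lemma 9.9]{Voe-ops}.
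\end{enumerate}
In each case $\hat c_n(x)=0$.

Now let $F$ have positive characteristic. Choose a complete discrete valuation ring $O$ with residue field $F$ whose fraction field $L$ has characteristic zero. The cyclotomic characters of $L$ and $F$ have the same image, so $\hat c_n$ vanishes for $L$. The map $H^n_\et(O,\mu_N^{\otimes n})\to H^n_\et(L,\mu_N^{\otimes n})$ is split injective, so $\hat c_n$ vanishes for $O$. Finally $K_n(O;\Z_\ell)\cong K_n(F;\Z_\ell)$ by Theorem~\ref{thm:local}(1).
\end{proof}

\begin{corollary}\label{cor:local}
Let $R$ be a local ring containing a field of characteristic different from $\ell$. Then $c_n^\et$ vanishes on $K_n(R)$.
\end{corollary}

\begin{proof}
We use a standard reduction, going back to Hoobler. By continuity we may assume that $R=P_0/I$, where $P_0$ is a local ring of an affine space over the prime field. Let $P$ be the henselization of $P_0$ along $I$, and let $L$ be its fraction field.

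Since $P$ is normal, it contains the algebraic closure of the prime field in $L$. This subfield embeds into the residue field of $R$, which is finitely generated, so it is finite over the prime field. Hence the cyclotomic character of $L$ has infinite image, and $\hat c_n$ vanishes for $L$. By Theorem~\ref{thm:local}(2) it vanishes for $P$. By Theorem~\ref{thm:local}(1) it vanishes for $R$.
\end{proof}

\subsection{The Hurewicz homomorphism}
The following comparison is well known; compare \cite{Sus,NS}.

\begin{lemma}\label{lem:hurewicz-chern}
Let $R$ be a local $\Z[1/\ell]$-algebra with infinite residue field. The composite
\[
K_n(R)\xrightarrow{h_n}K_n^M(R)\to H^n_\et(R,\mu_N^{\otimes n})
\]
is $\pm c_n^\et$.
\end{lemma}

\begin{proof}
The target of \eqref{eq:chern-space} is the space underlying a chain complex. So $c_n^\et$ is the composite of the Hurewicz map with a homomorphism
\[
c:H_n(\GL(R))\to H^n_\et(R,\mu_N^{\otimes n}).
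\]
The $n$-th Chern class vanishes on $\BGL_{n-1}$, so $c$ kills the image of $H_n(\GL_{n-1}(R))$. On the diagonal torus of $\GL_n$, the $n$-th Chern class is the product of the $n$ first Chern classes. So $c$ sends $[u_1]\times\dots\times[u_n]$ to the Galois symbol of $\{u_1,\dots,u_n\}$, up to a sign depending only on $n$. Now use Theorem~\ref{thm:suslin}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and let $R$ be a local ring containing an infinite field. Suppose that $R$ is regular, or that $(n-1)!$ is invertible in $R$. Then the image of $h_n:K_n(R)\to K_n^M(R)$ is $(n-1)!\,K_n^M(R)$.
\end{theorem}

\begin{proof}
The image contains $(n-1)!\,K_n^M(R)$ by Theorem~\ref{thm:suslin}, so we may assume $n\ge3$. Let $\ell$ be a prime dividing $(n-1)!$, and let $N$ be the largest power of $\ell$ dividing it. It suffices to show that $h_n$ vanishes modulo $N$.

If $\ell$ is invertible in $R$, this follows from Lemma~\ref{lem:hurewicz-chern}, Corollary~\ref{cor:local} and Theorem~\ref{thm:local}(3).

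Otherwise $R$ is regular of characteristic $\ell$. By Theorem~\ref{thm:local}(4) we may replace $R$ by its fraction field. By Theorem~\ref{thm:local}(5), $K_n(R)/N$ is then generated by the image of $K_n^M(R)$. On this image $h_n$ is multiplication by $\pm(n-1)!$.
\end{proof}

\begin{remark}
We do not treat local rings of mixed characteristic. Nor do we treat the $p$-primary part for singular local rings of characteristic $p<n$. Neither case occurs in Suslin's conjecture, which concerns fields.
\end{remark}

\subsection{Homotopy sheaves of general linear groups}
Let $k$ be an infinite perfect field of characteristic different from $2$. Asok and Fasel \cite{AF} define strictly $\A^1$-invariant sheaves $\mathbf S_n$ on smooth $k$-schemes, with epimorphisms $\mathbf K_n^M/(n-1)!\to\mathbf S_n$. For odd $n\ge3$, they identify $\mathbf S_{n+1}$ with the kernel of the epimorphism $\pi_n^{\A^1}(\BGL_n)\to\mathbf K_n$.

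\begin{corollary}\label{cor:sheaves}
For all $n\ge3$, the map $\mathbf K_n^M/(n-1)!\to\mathbf S_n$ is an isomorphism. In particular, for odd $n\ge3$ there is an exact sequence
\[
0\to\mathbf K^M_{n+1}/n!\to\pi_n^{\A^1}(\BGL_n)\to\mathbf K_n\to0 .
\]
\end{corollary}

\begin{proof}
For a finitely generated extension $F/k$, the quotient $\mathbf S_n(F)$ of $K_n^M(F)$ is the cokernel of $h_n$ \cite{AFW}. By Theorem~\ref{thm:main}, the map is therefore bijective on such fields. A morphism of strictly $\A^1$-invariant sheaves with this property is an isomorphism \cite{Morel}.
\end{proof}

\appendix
\section{Recollections on \texorpdfstring{$K$}{K}-theory and motivic cohomology}\label{app}

\subsection{Effective \texorpdfstring{$K$}{K}-theory}
The spectrum $\kgl$ is the effective cover of $\KGL$, and $\Omega^\infty\kgl\simeq\Z\times\BGL$. The cofiber sequence \eqref{eq:bott} is the computation of the slices of $\KGL$ by Voevodsky and Levine \cite{Voe-zero,Levine}. The spectrum $\kgl$ is very effective \cite{HJNTY}, so $\pi_{a,b}\kgl(F)=0$ for $a<b$.

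For a smooth scheme $X$, let $h(X)(U)$ be the groupoid of pairs $(Z,f)$, where $Z$ is a finite locally free $U$-scheme and $f:Z\to X$ is a morphism. Disjoint union makes $h(X)$ a presheaf of commutative monoids. Let
\[
\cZ_j=h(\A^j)\sslash h(\A^j\setminus0)
\]
be the homotopy quotient.

\begin{theorem}[\cite{HJNTY,Bac}]\label{thm:model}
For $j\ge1$ there are equivalences $L_\mot\cZ_j\simeq\Omega^\infty\Sigma^{2j,j}\kgl$ over $\Q$. The bonding maps are induced by
\[
\A^1\times h(\A^j)\to h(\A^{j+1}),\qquad(a,(Z,f))\mapsto(Z,(a,f)).
\]
\end{theorem}

\begin{proof}
We explain how to read this off from the references. They identify $\kgl$ with the motivic spectrum underlying the unit of the category of motivic spectra with finite flat transfers. By the cancellation theorem of \cite{Bac}, its $j$-th space is the group completion of the free motivic space with finite flat transfers on the pointed space $\A^j/(\A^j\setminus0)$. Cofibers of presheaves with transfers are given by the bar construction, and forgetting transfers commutes with sifted colimits and with $L_\mot$. So this free object is $L_\mot\cZ_j$. For $j\ge1$ it is connected, because $T^j$ is a suspension. Hence group completion does not change it.
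\end{proof}

\subsection{The norm residue theorem}

\begin{theorem}[Rost, Voevodsky \cite{Voe-2,Voe-l}]\label{thm:BK}
Let $F$ be a field, $\ell$ a prime invertible in $F$, $N$ a power of $\ell$, and $q\ge0$.
\begin{enumerate}
\item The map $H^i(F,\Z/N(q))\to H^i_\et(F,\mu_N^{\otimes q})$ is bijective for $i\le q$. Its source is $K_q^M(F)/N$ for $i=q$ and is zero for $i>q$.
\item $H^{q+1}_\et(F,\Z_{(\ell)}(q))=0$.
\item If $\ell=2$, then $H^{*,*}(F;\Z/2)=(K_*^M(F)/2)[\tau]$, with $\tau$ of bidegree $(0,1)$. The kernel of restriction to a quadratic extension $F(\sqrt a)$ on $K_*^M(F)/2$ is the ideal generated by $\{a\}$.
\end{enumerate}
\end{theorem}

Part (3) follows from (1) and the long exact sequence in Galois cohomology for a quadratic extension.

\subsection{Local rings}

\begin{theorem}[\cite{Sus,NS}]\label{thm:suslin}
Let $R$ be a local ring with infinite residue field. The map $H_n(\GL_n(R))\to H_n(\GL(R))$ is bijective. Sending $\{u_1,\dots,u_n\}$ to the class $[u_1]\times\dots\times[u_n]$ from the diagonal torus gives an isomorphism
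\[
K_n^M(R)\cong\operatorname{coker}\bigl(H_n(\GL_{n-1}(R))\to H_n(\GL_n(R))\bigr).
\]
The composite $K_n^M(R)\to K_n(R)\xrightarrow{h_n}K_n^M(R)$ is multiplication by $\pm(n-1)!$.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $N$ be a power of a prime $\ell$.
\begin{enumerate}
\item If $(P,I)$ is a henselian pair and $\ell\in P^\times$, then $K(P)\to K(P/I)$ is an equivalence after $\ell$-completion \cite{Gabber}.
\item If $P$ is a regular local ring containing a field, with fraction field $L$, and $\ell\in P^\times$, then $H^n_\et(P,\mu_N^{\otimes n})\to H^n_\et(L,\mu_N^{\otimes n})$ is injective \cite{CHK}.
\item If $R$ is a local ring containing an infinite field and $\ell\in R^\times$, then $K_n^M(R)/N\to H^n_\et(R,\mu_N^{\otimes n})$ is bijective \cite[\S7]{Kerz}.
\item If $R$ is a regular local ring containing an infinite field, with fraction field $L$, then $K_n^M(R)\to K_n^M(L)$ is universally injective. In particular it is injective modulo $N$ \cite[\S6]{Kerz}.
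\item If $F$ is a field of characteristic $\ell$, then $K_n^M(F)/N\to K_n(F)/N$ is bijective \cite{GL}.
\end{enumerate}
\end{theorem}

\end{document}
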